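\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\NL}{\mathrm{Eff}^{NL}}
\newcommand{\Pic}{\mathrm{Pic}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Extremal rays and slopes on moduli of K3 surfaces]{Exponentially many extremal rays and the slope of a typical divisor on the moduli space of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pseudoeffective cone of the moduli space of quasi-polarized K3 surfaces of large degree $2d$. The Picard rank is at most $d+1$, but we show that the cone has at least $e^{cd}$ extremal rays that are not of Noether--Lefschetz type. Exponentially many generators are needed even to approximate it within a bounded factor. We also locate its boundary, up to a constant, in a typical direction: a Gaussian combination of the Noether--Lefschetz divisors of discriminant at most $4d$ has slope of order $d^{1/4}$, while its slope in the Noether--Lefschetz cone is at least of order $(d/\log d)^{1/2}$. The results hold for every orthogonal modular variety whose lattice splits off $U^{\oplus2}\oplus E_8(-1)$.
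\end{abstract}

\maketitle

\section{Introduction}

Noether--Lefschetz (NL) divisors account for all divisor classes on the moduli space $\F_{2d}$ of quasi-polarized K3 surfaces of degree $2d$. They span the rational Picard group \cite{BLMM17}, and Barros, He and Kiefer \cite[Theorem 1.2]{BHK26} showed that the $d+1$ irreducible ones of discriminant at most $4d$ suffice. The cone $\NL(\F_{2d})$ spanned by all irreducible NL divisors is polyhedral \cite{BM19} and computable \cite{BBFW25}. The pseudoeffective cone $\Eff(\F_{2d})\subset\Pic_\R(\F_{2d})$ has been much harder to reach. Many NL divisors of small discriminant are extremal in it \cite{BFZ25}. For $d=1$, as for cubic fourfolds, the one remaining ray is bounded in \cite{BHK26} by means of a slope. Whether $\Eff(\F_{2d})$ is polyhedral, and how it compares with the NL cone, are questions going back to \cite{Pet15,BM19}; see \cite[Section 1.3]{BFZ25}. We take up two quantitative forms of them:
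\begin{enumerate}
\item A short uniform list of divisors generates the Picard group. Can any short list generate the effective cone?
\item Where is the boundary of the effective cone, and how far is it from the NL cone?
\end{enumerate}
For large $d$ we answer the first question negatively, and we locate the boundary up to a constant factor in a typical direction.

\subsection{Generators of $\Eff(\F_{2d})$}
Our main result says that the number of extremal rays is at least exponential in the Picard rank.

\begin{theorem}\label{thm:rays}
There is a constant $c>0$ such that, for all sufficiently large $d$, the cone $\Eff(\F_{2d})$ has at least $e^{cd}$ extremal rays that contain no Noether--Lefschetz divisor.
\end{theorem}

These rays are not small perturbations of a simpler cone. Let $\lambda$ be the Hodge class and put $\deg D=D\cdot\lambda^{18}/\lambda^{19}$. The map $D\mapsto D+M\deg(D)\lambda$ shrinks the effective cone towards the ray of $\lambda$ by the factor $M+1$.

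\begin{theorem}\label{thm:approx}
For every $M\geq0$ there is $c_M>0$ with the following property for all sufficiently large $d$. Let $\mathcal G$ be a set of pseudoeffective classes on $\F_{2d}$. If the closed cone spanned by $\mathcal G$ and $\NL(\F_{2d})$ contains $D+M\deg(D)\lambda$ for every effective divisor $D$, then $\#\mathcal G\geq e^{c_Md}$.
\end{theorem}

\subsection{The slope of a typical divisor}
For a class $E\in\Pic_\R(\F_{2d})$ we put
\[
s(E)=\inf\{s>0\mid s\lambda-E\in\Eff\},\qquad
s^{NL}(E)=\inf\{s>0\mid s\lambda-E\in\NL\}.
\]
The slopes studied in \cite{BHK26} are of this form, with $E$ the unigonal divisor of $\F_2$ or the divisor $\mathcal C_2$ for cubic fourfolds. Knowing the function $s$ is the same as knowing the effective cone.

Let $P_0,\dots,P_d$ be the irreducible NL divisors of discriminant at most $4d$, normalized to be reduced on the period domain.

\begin{theorem}\label{thm:slope}
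Let $E=\sum_{i=0}^d\xi_iP_i$, where the $\xi_i$ are independent standard Gaussian variables. There are constants $c,C>0$ such that, with probability tending to $1$ as $d\to\infty$,
\[
c\,d^{1/4}\leq s(E)\leq C\,d^{1/4}
\qquad\text{and}\qquad
s^{NL}(E)\geq c\,(d/\log d)^{1/2}.
\]
\end{theorem}

The expectation of $-E^2\lambda^{17}/\lambda^{19}$ has order $d^{1/2}$ by Lemma \ref{lem:heegner}. Thus $d^{1/4}$ is the scale at which $s\lambda-E$ crosses the quadric $D^2\lambda^{17}=0$. In a typical direction the effective cone is comparable to this round cone, and the NL cone is narrower by a power of $d$.

All three statements are proved for general orthogonal modular varieties in Theorems \ref{thm:general} and \ref{thm:generalslope}. We do not decide whether the number of extremal rays is finite. The constants are not computed, so nothing is claimed for small $d$.

\subsection{Comments on the proofs}
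The usual way to produce effective divisors without Borcherds products is to count the conditions imposed on a modular form by vanishing along Heegner divisors, as in \cite{GHS08,Ma18}. That count cannot detect the cancellation between the positive and negative parts of $E$, each of which has degree of order $d^{1/2}$. We use Demailly's holomorphic Morse inequalities \cite{Dem85} instead. About $d^{1/2}$ of the $P_i$ pass near a typical point, so the curvature of $E$ there has size about $d^{1/4}$. At the cusps we make the curvature very negative, following the idea of Marinescu's inequalities for pseudoconcave manifolds \cite{Mar96}.

A polytope inside a ball that contains most of a comparable ball has exponentially many vertices; compare \cite{FLM77}. To deduce Theorems \ref{thm:rays} and \ref{thm:approx} we must therefore control the prime divisors far outside the round cone. There are few of them, because distinct prime divisors meet non-negatively. A tube inequality in the manner of Hwang and To \cite{HT02} limits the effect of each one, and we remove them all with the \v{S}id\'ak inequality, as Gluskin did in \cite{Glu89}.

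\section{Preliminaries}

Throughout, $\Lambda=U^{\oplus2}\oplus E_8(-1)\oplus L$ with $L$ even and negative definite. Its signature is $(2,n)$ with $n\geq10$, and its quadratic form is $q(v)=(v,v)/2$. We put
\[
k=1+n/2,\qquad A=\Lambda^\vee/\Lambda,\qquad N=\#A.
\]
Let $\F_\Lambda=\mathcal D/\Gamma$ be the quotient of the type IV domain by the stable orthogonal group. For $\F_{2d}$ one has $n=19$ and $N=2d$.

Constants $c,C>0$, and those implied by $O$ and $\asymp$, depend only on $n$ unless a subscript says otherwise. They may change from line to line. We will fix a parameter $y\in(0,1]$ and always assume that $N$ is large in terms of $n$ and $y$. The symbol $o(1)$ and the words \emph{with high probability} refer to $N\to\infty$ with $n$ and $y$ fixed.

\subsection{Intersection numbers}
We compute on the smooth cover $X\to\F_\Lambda$ given by a neat normal subgroup of finite index. Its Baily--Borel boundary has dimension at most one. Hence $n-2$ general members of a large multiple of $\lambda$ cut out a smooth projective surface $S\subset X$. Using $S$ we define
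\[
Q(D,E)=\frac{D\cdot E\cdot\lambda^{n-2}}{\lambda^n},\qquad
\deg D=Q(D,\lambda),\qquad
\langle D,E\rangle=\deg D\deg E-Q(D,E).
\]
The map $\Pic_\R(\F_\Lambda)\to H^2(S,\R)$ is injective by \cite{BLMM17} and the Lefschetz theorem for quasi-projective varieties \cite{GM88}. By the Hodge index theorem, $\langle\ ,\ \rangle$ is therefore positive semi-definite with kernel $\R\lambda$. We write $\|D\|^2=\langle D,D\rangle$. Since $\lambda$ is ample on the Baily--Borel model, it lies in the interior of $\Eff(\F_\Lambda)$.

Let $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and let $\omega=-dd^c\log(Z,\bar Z)$ be the Chern form of $\lambda$. It is a complete K\"ahler form on $X$. For every subvariety $Y\subset X$ one has $\int_Y\omega^{\dim Y}=\lambda^{\dim Y}\cdot\overline Y$, by \cite{Mum77} applied on a resolution of $Y$. We write $\Av_Y$ for the average over $Y$ with respect to $\omega^{\dim Y}$, and $\Av=\Av_X$.

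For $z=[Z]\in\mathcal D$ and $v\in\Lambda_\R$ put
\[
u_v(z)=\frac{|(v,Z)|^2}{(Z,\bar Z)},\qquad q_z(v)=2u_v(z)-q(v).
\]
Then $u_v(z)$ is the value of $q$ on the projection of $v$ to the positive plane of $z$, and $q_z$ is the positive definite majorant of $q$.

\subsection{Heegner divisors}
For $\mu\in A$ and positive $m\in\Z-q(\mu)$, the Heegner divisor $H_{m,\mu}$ is the sum of the hyperplanes $v^\perp$ over all $v\in\mu+\Lambda$ with $q(v)=-m$. Keep only the vectors that are primitive in $\Lambda^\vee$, and only one of $\pm v$ if $2\mu=0$. This gives a divisor $P$; we call its set of vectors $V(P)$ and put $m(P)=m$.

The divisor $P$ is non-empty and reduced on $\mathcal D$. It is irreducible on $\F_\Lambda$ by Eichler's criterion \cite[Lemma 4.3]{BM19}, and it is indexed by $(m,\pm\mu)$. The letters $P,P'$ always denote such \emph{primitive Heegner divisors}, and $\NL(\F_\Lambda)$ is the cone they span. On $\F_{2d}$ they are the irreducible NL divisors, of discriminant $4d\,m(P)$.

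We use Siegel's mean value formula \cite{Sie51,Wei65}; see also \cite[Section 4]{Kud03}. For $j\in q(\mu)+\Z$ let
\[
\mathfrak S(j,\mu)=\prod_p\ \lim_{a\to\infty}p^{-a(n+1)}\#\{x\in\Lambda/p^a\Lambda\mid q(\mu+x)\equiv j \bmod p^a\}.
\]
Then for measurable $F\geq0$,
\begin{equation}\label{eq:siegel}
\Av\sum_{\substack{0\neq v\in\mu+\Lambda\\ q(v)=j}}F(u_v)
=\frac{(2\pi)^k\,\mathfrak S(j,\mu)}{\Gamma(k-1)\sqrt N}\int_{\max(0,j)}^\infty F(u)(u-j)^{k-2}\,du .
\end{equation}
By \cite[Theorem I]{Kud03} and \cite{BK01},
\begin{equation}\label{eq:degree}
\deg H_{m,\mu}=\frac{(2\pi)^k\,\mathfrak S(-m,\mu)}{\Gamma(k)\sqrt N}\,m^{n/2}.
\end{equation}
Both formulas hold for any even lattice of signature $(2,n)$ that splits off $U\oplus E_8(-1)$. No sum over a genus occurs, because the associated Shimura variety is then connected.

The $p$-adic density of an integer $j$ in $U\oplus E_8(-1)$ is $(1-p^{-5})\sum_{p^i\mid j}p^{-4i}$, and primitive vectors contribute at least $1-p^{-5}$ to it. Averaging over the remaining coordinates gives $\mathfrak S(j,\mu)\asymp1$. The same holds if only primitive vectors are counted.

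Combining \eqref{eq:siegel} and \eqref{eq:degree} with M\"obius inversion \cite[Lemma 4.2]{BM19} gives, for $m=m(P)$,
\begin{equation}\label{eq:tube}
\Av\sum_{v\in V(P)}F(u_v)=\deg P\int_0^\infty F(u)\,d\big((1+u/m)^{n/2}\big).
\end{equation}

\begin{lemma}\label{lem:heegner}
Write $m=m(P)$ and $m'=m(P')$.
\begin{enumerate}
\item For fixed $0\leq a<b\leq1$, the number of $P$ with $a<m\leq b$ is $(b-a+o(1))N/2$.
\item $\deg P\asymp m^{n/2}N^{-1/2}$.
\item $Q(P,P')/\deg P=-\delta_{PP'}+\theta$, where
$0\leq\theta\leq C\,m'^{(n-1)/2}(1+\sqrt{mm'})(mN)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For an integer $j\neq0$ one has $|\sum_{\mu}e^{2\pi ijq(\mu)}|^2\leq N\,\#A[j]\leq N|j|^{n+2}$. By Weyl's criterion the values $q(\mu)$ become equidistributed modulo $1$. Each $\mu$ gives exactly one $m\in(0,1]$, and only $O(1)$ classes satisfy $2\mu=0$.

(2) M\"obius inversion in \eqref{eq:degree} replaces each local density by the density of primitive vectors.

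(3) We follow the pull-back computation of \cite{BFZ25}. By Eichler's criterion there is $v\in V(P)$ in $U\oplus L^\vee$, so $\Lambda_v=\Lambda\cap v^\perp$ splits off $U\oplus E_8(-1)$. Its discriminant group has order $2mN$, since $v$ is primitive in $\Lambda^\vee$. The number $Q(P,P')/\deg P$ is the degree of the pull-back of $P'$ to $\F_{\Lambda_v}$.

The hyperplane $v^\perp$ has normal bundle $\lambda^{-1}$, which accounts for $-\delta_{PP'}$. Any other $w\in V(P')$ whose hyperplane meets $v^\perp$ has $(v,w)^2<4mm'$. As $(v,w)$ is fixed modulo $\Z$, it takes $O(1+\sqrt{mm'})$ values. For a given value, the projections of the vectors $w$ to $v^\perp$ are distinct and lie in one coset of $\Lambda_v$ in $\Lambda_v^\vee$. They all have the same value $-m''$ of $q$, with $m''\leq m'$. By \eqref{eq:degree} for $\Lambda_v$, they contribute $O(m'^{(n-1)/2}(mN)^{-1/2})$.
\end{proof}

The rays of the $P$ converge to the ray of $\lambda$ as $m(P)\to\infty$ \cite{BM19}. We need a version that is uniform in the lattice.

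\begin{lemma}\label{lem:large}
There is an integer $b=b(n)$ such that $\|P\|\leq N^{-1}\deg P$ whenever $m(P)>N^b$. In particular this holds for all but at most $N^{b+1}$ of the $P$.
\end{lemma}

\begin{proof}
By \cite{Bor99}, the series $g(\tau)=\sum_{m>0,\mu}H_{m,\mu}e^{2\pi im\tau}\mathfrak e_\mu$ is a cusp form of weight $k$ for a unitary representation, with values in the Hermitian space $(\Pic_\R/\R\lambda)\otimes\mathbb C[A]$. Hence $B=\sup(\operatorname{Im}\tau)^{k/2}\|g(\tau)\|$ is attained at a point with $\operatorname{Im}\tau\geq\sqrt3/2$. Parseval's identity on the line $\operatorname{Im}\tau=1/j$ gives
\begin{equation}\label{eq:hecke}
\sum_{m\leq j,\ \mu}\|H_{m,\mu}\|^2\leq CB^2j^k .
\end{equation}
Each $\mu$ occurs once with $m\in(j-1,j]$, so this part of $g(\tau)$ has norm at most $CBj^{k/2}e^{-2\pi(j-1)\operatorname{Im}\tau}$. For a suitable $j_0=j_0(n)$, the terms with $m>j_0$ therefore contribute at most $B/2$ to the supremum.

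The other terms contribute at most $N^C$. Indeed $m\geq1/2N$ always, and $\|P\|^2\leq\deg P+(\deg P)^2$ by Lemma \ref{lem:heegner}(3). Thus $B\leq N^C$.

M\"obius inversion writes $P$ in terms of at most $N\sqrt{2Nm}$ Heegner divisors of index at most $m=m(P)$. By \eqref{eq:hecke} and Lemma \ref{lem:heegner}(2), $\|P\|/\deg P\leq N^Cm^{(3-k)/2}$ for $m\geq1$. This suffices, as $k\geq6$.
\end{proof}

For $y\in(0,1]$ we put
\[
I_y=\{P\mid m(P)\leq y\},\qquad \Sigma=y^k\sqrt N .
\]
By Lemma \ref{lem:heegner}, $\sum_{P\in I_y}\deg P\asymp\Sigma$, with constants independent of $y$.

\subsection{Short vectors and the cusps}
Define functions on $X$ by
\[
h=\max\Big(1,\ \max_{0\neq e\in\Lambda,\ q(e)=0}u_e^{-1}\Big),\qquad
\vartheta_y(z)=\sum_{v\in\Lambda}e^{-2\pi yq_z(v)},\qquad
n_{P,y}=\#\{v\in V(P)\mid u_v\leq y\}.
\]

\begin{lemma}\label{lem:short}
\begin{enumerate}
\item $\vartheta_y\leq C_yh$, and $h$ is a proper function on $X$.
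\item $\sum_{P\in I_y}n_{P,y}\leq C\Sigma\,\vartheta_y$ and $\sum_{P\in I_y}n_{P,y}^2\leq C\Sigma\,\vartheta_y^2$.
\item $\Av(\vartheta_y-1)\leq C_yN^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|q(v)|\leq q_z(v)$ and $|(v,w)|\leq2\sqrt{q_z(v)q_z(w)}$. By integrality, the vectors of $\Lambda$ with $q_z<1/2$ span a totally isotropic sublattice. It has rank at most two, and its non-zero vectors have $q_z\geq2/h$. So there are $O(h)$ such vectors. Covering $\Lambda_\R$ by small balls gives the bound on $\vartheta_y$. Properness follows from Mahler's compactness criterion.

(2) A vector counted by $n_{P,y}$ has $q_z\leq3y$. Poisson summation gives
\[
\sum_{v\in\Lambda^\vee}e^{-2\pi q_z(v)/y}=\Sigma\,\vartheta_y(z),\qquad
\sum_{v\in\mu+\Lambda}e^{-2\pi q_z(v)/y}\leq\vartheta_{1/y}(z)\leq\vartheta_y(z).
\]
The first formula bounds the sum of the $n_{P,y}$, and the second bounds their maximum.

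(3) Apply \eqref{eq:siegel} with $\mu=0$ and $F(u)=e^{-2\pi y(2u-j)}$, and sum over $j\in\Z$.
\end{proof}

Eigenvalues, traces and operator norms $|\alpha|$ of real $(1,1)$-forms are taken with respect to $\omega$. Let $T(\alpha)$ be the sum of the $n-1$ largest eigenvalues of $\alpha$. It is the largest trace of $\alpha$ on a complex hyperplane, so it is subadditive.

Let $v\neq0$ and $q(v)=-m\leq0$. Away from $v^\perp$ one has $dd^c\log u_v=\omega$. For a function $\chi$ and $f(u)=u\chi'(u)$, it follows that
\begin{equation}\label{eq:hess}
dd^c\chi(u_v)=f(u_v)\,\omega+u_vf'(u_v)\,\nu_v,\qquad
\nu_v=\tfrac{i}{2\pi}\,\partial\log u_v\wedge\bar\partial\log u_v .
\end{equation}
The form $\nu_v$ is semi-positive of rank one, and
\begin{equation}\label{eq:trace}
\operatorname{tr}\nu_v=2(1+m/u_v).
\end{equation}
To see this, normalize $(Z,\bar Z)=1$ and identify the tangent space with $\{Z,\bar Z\}^\perp$, with metric $-(w,\bar w)$. Then $\partial\log u_v(w)=(v,w)/(v,Z)$, and the projection of $v$ to this space has squared length $2(u_v+m)$.

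Fix once and for all a smooth non-increasing function $\kappa$ with $\kappa=1$ on $[0,1/2]$ and $\kappa=0$ on $[1,\infty)$. Put
\[
\phi=\sum_{0\neq e\in\Lambda,\ q(e)=0}\kappa(u_e)\,u_e^{-2}.
\]

\begin{lemma}\label{lem:phi}
The function $\phi\geq0$ is smooth and proper on $X$. It satisfies $|dd^c\phi|\leq Ch^3$ and $T(dd^c\phi)\leq C-h^2$.
\end{lemma}

\begin{proof}
The sum is locally finite and has $O(h)$ non-zero terms at each point. The terms with $u_e\geq1/2$ have bounded complex Hessian. By \eqref{eq:hess}, a term with $u_e\leq1/2$ has complex Hessian $u_e^{-2}(4\nu_e-2\omega)$. Its norm is $O(h^2)$, and by \eqref{eq:trace} its value of $T$ is $(10-2n)u_e^{-2}\leq-10u_e^{-2}$. If $h\geq2$, one of these terms has $u_e=1/h$. Then $\phi\geq h^2$ and $T(dd^c\phi)\leq Ch-10h^2$. If $h<2$, the bounds are clear.
\end{proof}

\section{Morse inequalities and the slope of a random divisor}

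For a real $(1,1)$-form $\alpha$ write $\det\alpha=\alpha^n/\omega^n$. Let $\det^+\alpha$ equal $\det\alpha$ if $\alpha$ has no negative eigenvalue, and $0$ otherwise. Let $\det^-\alpha$ equal $\det\alpha$ if $\alpha$ has at most one negative eigenvalue, and $0$ otherwise. Both functions are locally Lipschitz, with gradient $O(|\alpha|^{n-1})$. We use the following form of the holomorphic Morse inequalities.

\begin{theorem}[{\cite[Theorem 3.2.13]{MM07}}]\label{thm:morse}
Let $\mathcal L$ be a Hermitian line bundle with Chern form $\alpha$ on a complete K\"ahler manifold $(X,\omega)$ of dimension $n$. Suppose there are a compact set $K$ and a constant $C_0$ such that, for large $p$, all compactly supported $\mathcal L^p$-valued forms $w$ of type $(0,0)$ or $(0,1)$ satisfy
\[
\|w\|_{L^2}^2\leq\frac{C_0}{p}\big(\|\bar\partial w\|_{L^2}^2+\|\bar\partial^*w\|_{L^2}^2\big)+C_0\int_K|w|^2 .
\]
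Then for every relatively compact open set $\Omega\supset K$ with smooth boundary, as $p\to\infty$,
\[
\frac{p^n}{n!}\int_\Omega({\det}^-\alpha)\,\omega^n-o(p^n)\ \leq\ \dim H^0_{(2)}(X,\mathcal L^p)\ \leq\ \frac{p^n}{n!}\int_\Omega({\det}^+\alpha)\,\omega^n+o(p^n).
\]
\end{theorem}

We give $\mathcal O(P)$ a metric whose curvature is supported near $P$. For $v\in V(P)$ and $m=m(P)$ put $g_v=-\int_{u_v/m}^\infty\kappa(t)\,dt/t$. Near $v^\perp$ this is $\log u_v$ plus a constant. Hence $\log|1_P|^2=\sum_vg_v$ defines a smooth metric on $\mathcal O(P)$. By \eqref{eq:hess} its Chern form is
\[
\psi_P=\sum_{v\in V(P)}\psi_v,\qquad
\psi_v=-f(u_v)\,\omega-u_vf'(u_v)\,\nu_v,\qquad f(u)=\kappa(u/m).
\]
We have $|\psi_v|\leq C$, and $\psi_v=0$ unless $u_v\leq m$. By \eqref{eq:trace}, $\psi_v^2\omega^{n-2}/\omega^n=f^2+\frac4n(u_v+m)ff'$. So \eqref{eq:tube} gives
\begin{equation}\label{eq:self}
\Av\sum_{v\in V(P)}\frac{\psi_v^2\,\omega^{n-2}}{\omega^n}
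=\deg P\int_0^\infty d\big(f(u)^2(1+u/m)^{n/2}\big)=-\deg P .
\end{equation}

For a $\mathbb Q$-divisor class $D$ put $\vol(D)=\limsup n!\,h^0(X,pD)/(p^n\lambda^n)$, taken over sufficiently divisible $p$. Thus $\vol(\lambda)=1$. For $a\in\R^{I_y}$ put
\[
D_a=\lambda+\sum a_PP,\qquad \alpha_a=\omega+\sum a_P\psi_P+dd^c\phi,\qquad V^\pm(a)=\Av{\det}^\pm\alpha_a .
\]

\begin{proposition}\label{prop:morse}
The functions $V^\pm$ are continuous, and $V^-(a)\leq\vol(D_a)\leq V^+(a)$ for rational $a$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:short} and \ref{lem:phi} give $T(\alpha_a)\leq C_{\Lambda,a}h-h^2$, locally uniformly in $a$. So $T(\alpha_a)\leq-1$ and $T(dd^c\phi)\leq-1$ outside a compact set $K$. There $\alpha_a$ has at least two negative eigenvalues, and hence $\det^\pm\alpha_a=0$. Continuity follows.

For rational $a$, the form $\alpha_a$ is the Chern form of $D_a$ for the product of the metrics above with $e^{-\phi}$. The Bochner--Kodaira inequality for compactly supported $pD_a$-valued forms of type $(0,0)$ and $(0,1)$ has curvature term at least $-p\operatorname{tr}\alpha_a$ and $-pT(\alpha_a)$ respectively, up to a positive normalizing constant. Both are at least $p$ outside $K$ and are $O(p)$ on $K$. Hence Theorem \ref{thm:morse} applies.

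It remains to identify $L^2$ holomorphic sections with algebraic ones. All holomorphic sections are algebraic, because the Baily--Borel model is normal with boundary of codimension at least two. We claim that all holomorphic sections $F\neq0$ of $pD_a$ are bounded, and hence $L^2$.

Let $R$ be a large regular value of $\phi$, and let $z$ be a maximum point of $\log|F|^2$ on $\{\phi\leq R\}$. Then $d\log|F|^2=\ell\,d\phi$ at $z$ for some $\ell\geq0$, with $\ell=0$ if $z$ is an interior point. By the second order condition, the form
\[
dd^c(\log|F|^2-\ell\phi)=-p\alpha_a-\ell\,dd^c\phi
\]
is semi-negative on some complex hyperplane at $z$. Outside $K$ it has positive trace on every hyperplane. So $z\in K$, and letting $R\to\infty$ proves the claim.
\end{proof}

For $\xi\in\R^{I_y}$ write $E_\xi=\sum\xi_PP$.

\begin{proposition}\label{prop:random}
There are $c,C>0$, independent of $y$, such that a standard Gaussian vector $\xi\in\R^{I_y}$ satisfies $c\,\Sigma^{1/2}\leq s(E_\xi)\leq C\,\Sigma^{1/2}$ with high probability.
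\end{proposition}

\begin{proof}
Fix $t\in(0,1]$ and put $a=-t\Sigma^{-1/2}\xi$. Then $\alpha_a=\omega+t\psi+dd^c\phi$, where $\psi=-\Sigma^{-1/2}\sum\xi_P\psi_P$. At each point $\psi$ is a centered Gaussian vector in a space of dimension $n^2$. Since $|\psi_P|\leq Cn_{P,y}$, Lemma \ref{lem:short}(2) gives
\begin{equation}\label{eq:moments}
\EE|\psi|^j\leq C_j\,\vartheta_y^j\qquad(j\geq1).
\end{equation}

Let $G$ be the open set $\{\vartheta_y<1+e^{-24\pi}\}$. At its points $\Lambda$ has no non-zero vector with $q_z\leq12$. So on $G$ we have $\phi=0$, and each sum $\psi_P$ has at most one non-zero term. By Lemma \ref{lem:short}(3),
\begin{equation}\label{eq:bad}
\Av(1_{X\setminus G})\leq\Av(1_{X\setminus G}\,\vartheta_y)=o(1).
\end{equation}

\emph{The complement of $G$.} If $\det^\pm\alpha_a\neq0$, then $T(\alpha_a)>0$, and so $n|\psi|\geq h^2-C$ by Lemma \ref{lem:phi}. By \eqref{eq:moments} and $\vartheta_y\leq C_yh$, this has probability at most $C_{j,y}h^{-j}$ for every $j$. Also $|\det\alpha_a|\leq C(h^3+|\psi|)^n$. The Cauchy--Schwarz inequality gives $\EE|\det^\pm\alpha_a|\leq C_y$ at every point of $X$. By \eqref{eq:bad}, $V^\pm(a)$ therefore differs from
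\[
W^\pm=\Av\big(1_G\,{\det}^\pm(\omega+t\psi)\big)
\]
by a random variable whose absolute value has expectation $o(1)$.

\emph{The expectation of $W^\pm$.} The functions $\det^\pm(\omega+t\psi)$ agree with the determinant when $|t\psi|<1$. Hence
\[
{\det}^\pm(\omega+t\psi)=1+t\operatorname{tr}\psi+\binom n2t^2\,\frac{\psi^2\omega^{n-2}}{\omega^n}+O(|t\psi|^3+|t\psi|^n).
\]
On $G$ we have $\EE\psi=0$ and $\EE\psi^2=\Sigma^{-1}\sum_P\sum_v\psi_v^2$, and the error term has expectation $O(t^3)$ by \eqref{eq:moments}. The form $\Sigma^{-1}\sum_P\sum_v\psi_v^2$ is $O(\vartheta_y)$ on all of $X$ by Lemma \ref{lem:short}(2). So \eqref{eq:bad} and \eqref{eq:self} give
\[
\EE W^\pm=1-\binom n2t^2\,\Sigma^{-1}\sum_{P\in I_y}\deg P+O(t^3)+o(1).
\]

\emph{The variance of $W^\pm$.} We have
\[
|\partial W^\pm/\partial\xi_P|\leq C\Sigma^{-1/2}\Av\big(1_G\,|\psi_P|\,(1+|\psi|)^{n-1}\big).
\]
By \eqref{eq:moments} and \eqref{eq:tube}, the root mean square of the right side is $O(\Sigma^{-1/2}\deg P)$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}W^\pm\leq C\Sigma^{-1}\sum(\deg P)^2=o(1)$.

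\emph{Conclusion.} Recall that $\Sigma^{-1}\sum\deg P\asymp1$. We can thus choose $t,\varepsilon>0$, depending only on $n$, such that with high probability $V^-(a)>0$ and $V^+(a)<1-\varepsilon$. By Proposition \ref{prop:morse}, the first inequality makes $D_{a'}$ effective for all rational $a'$ near $a$. So $D_a$ is pseudoeffective, and $s(E_\xi)\leq\Sigma^{1/2}/t$.

Choose an integer $l=l(n)$ with $(1-1/l)^n>1-\varepsilon$, and suppose $s(E_\xi)<\Sigma^{1/2}/(lt)$. Then $D_{la}$ is interior to the effective cone, so $D_{la'}$ is effective for rational $a'$ near $a$. Since $D_{a'}=(1-1/l)\lambda+D_{la'}/l$, we get $V^+(a')\geq\vol(D_{a'})\geq(1-1/l)^n$. Letting $a'\to a$ contradicts $V^+(a)<1-\varepsilon$.
\end{proof}

\section{Extremal rays of the effective cone}

For a prime divisor $D$ on $\F_\Lambda$ we write $x_D=D/\deg D$.

\subsection{Arbitrary prime divisors}
The first estimate bounds the intersection of $D$ with the Heegner divisors of small index. What matters is that the power of $y$ is larger than the one in $\Sigma$.

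\begin{proposition}\label{prop:tube}
For every prime divisor $D$,
\[
\sum_{P\in I_y,\ P\neq D}Q(x_D,P)^2\leq C\,y^{n-1}\sqrt N .
\]
\end{proposition}

\begin{proof}
We also write $D$ for its reduced preimage in $X$. We first show
\begin{equation}\label{eq:escape}
\Av_Dh^2\leq C .
\end{equation}
Let $\zeta$ be smooth, concave, non-decreasing and eventually constant, with $\zeta'=1$ on $[0,R]$. Since $\phi$ is proper, Stokes' theorem gives $\int_Ddd^c\zeta(\phi)\wedge\omega^{n-2}=0$. Moreover $dd^c\zeta(\phi)\leq\zeta'(\phi)\,dd^c\phi$. Lemma \ref{lem:phi} now gives $\Av_D\big(\zeta'(\phi)(C-h^2)\big)\geq0$, and \eqref{eq:escape} follows as $R\to\infty$.

Next fix $P\neq D$ with $m=m(P)\leq y$, and put
\[
f(u)=(1+u/m)^{-(n-1)/2}\kappa(u),\qquad \beta_v=f(u_v)\,\omega+u_vf'(u_v)\,\nu_v .
\]
Since $f'\leq0$, \eqref{eq:trace} shows that the trace of $\beta_v$ on any complex hyperplane is at least
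\begin{equation}\label{eq:beta}
(n-1)f+2(u_v+m)f'=2(u_v+m)(1+u_v/m)^{-(n-1)/2}\kappa'(u_v)\geq-Cm^{(n-1)/2}\,1_{u_v\leq1}.
\end{equation}

For $\delta>0$ let $\chi_\delta$ be the smooth function on $[0,\infty)$ that vanishes for $u\geq1$ and has $\chi_\delta'(u)=f(u)/(u+\delta)$. By \eqref{eq:hess},
\[
dd^c\chi_\delta(u_v)=\frac{u_v}{u_v+\delta}\,\beta_v+f(u_v)\,\Theta_{v,\delta},\qquad
\Theta_{v,\delta}=dd^c\log(u_v+\delta)-\frac{u_v}{u_v+\delta}\,\omega\geq0 .
\]
The function $g_\delta=\sum_{v\in V(P)}\chi_\delta(u_v)$ on $X$ has $O(h)$ non-zero terms at each point. So $|dg_\delta|$ and $|dd^cg_\delta|$ are bounded by a multiple of $h$, and they are integrable on $D$ by \eqref{eq:escape}. As $\omega$ is complete, there are compactly supported cut-off functions with gradient tending uniformly to zero. Stokes' theorem then gives $\int_Ddd^cg_\delta\wedge\omega^{n-2}=0$. Together with \eqref{eq:beta} this yields
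\[
\int_D\sum_vf(u_v)\,\Theta_{v,\delta}\wedge\omega^{n-2}\leq Cm^{(n-1)/2}\int_Dn_{P,1}\,\omega^{n-1}.
\]

By the Poincar\'e--Lelong formula, the positive measures on the left converge weakly, as $\delta\to0$, to $\omega^{n-2}$ on the intersection cycle $D\cdot P$. Mass is lower semicontinuous, so
\[
0\leq Q(x_D,P)\leq Cy^{(n-1)/2}\Av_Dn_{P,1}.
\]
Finally, Minkowski's inequality, Lemma \ref{lem:short} with $y=1$, and \eqref{eq:escape} give
\[
\Big(\sum_{P\in I_1}(\Av_Dn_{P,1})^2\Big)^{1/2}\leq\Av_D\Big(\sum_{P\in I_1}n_{P,1}^2\Big)^{1/2}\leq CN^{1/4}\Av_Dh\leq CN^{1/4}.\qedhere
\]
\end{proof}

The second estimate counts the prime divisors that are far from $\lambda$. It is a one-sided form of Welch's bound \cite{Wel74}.

\begin{lemma}\label{lem:code}
For $0<a\leq1/5$, the number of prime divisors $D$ with $\|x_D\|^2\geq1/a$ is at most
\[
CN(1+aN)\exp(Ca^{3/2}N).
\]
\end{lemma}

\begin{proof}
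By \cite[Theorem 3.9]{BHK26}, the Picard group is spanned by the $P$ with $m(P)\leq\lfloor k/12\rfloor+1$. So $\Pic_\R/\R\lambda$ embeds isometrically in $\R^\rho$ for an integer $\rho\asymp N$. Distinct prime divisors have $Q(D,D')\geq0$, that is, $\langle x_D,x_{D'}\rangle\leq1$. Thus $B$ divisors as in the statement give $B$ unit vectors in $\R^\rho$ whose inner products satisfy $t_{ii'}\leq a$ for $i\neq i'$.

For each $l\geq1$ the matrix $(t_{ii'}^l)$ is positive semi-definite, of trace $B$ and rank at most $\binom{\rho+l-1}{l}$. In particular the sum of its entries is non-negative. Therefore
\begin{equation}\label{eq:welch}
\sum_{i,i'}|t_{ii'}|^{l}\leq2B+2B^2a^{l}\quad(l\text{ odd}),\qquad
\sum_{i,i'}t_{ii'}^{2j}\geq B^2\binom{\rho+j-1}{j}^{-1}.
\end{equation}
Take $j=\lceil25a^2\rho\rceil\leq\rho$. Then $\binom{\rho+j-1}{j}\leq(2e\rho/j)^j\leq(2a)^{-2j}$. The power mean inequality and \eqref{eq:welch} give $(2a)^{2j+1}\leq2/B+2a^{2j+1}$, and so $B\leq a^{-2j-1}$.

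If $j\geq2$, then $2j+1\leq150a^2\rho$. Since $\log(1/a)\leq a^{-1/2}$, we get $B\leq\exp(150a^{3/2}\rho)$. If $j=1$, then $Ba^3\leq1$. The Cauchy--Schwarz inequality and \eqref{eq:welch} with $l=1,3$ give $(B^2/\rho)^2\leq8B^2(1+Ba)$. Hence $B\leq8\rho(1+a\rho)$.
\end{proof}

In particular the classes $x_D$ form a bounded set. So $\Eff(\F_\Lambda)$ is the cone over a compact convex set in the hyperplane $\deg=1$, and it is spanned by its extremal rays.

\subsection{Counting generators}
Put
\[
J=\{P\mid y/2<m(P)\leq y\},\qquad r=\#J\asymp yN .
\]
By Lemma \ref{lem:heegner}, $\deg P\asymp y^{n/2}N^{-1/2}\asymp\Sigma/r$ for $P\in J$.

\begin{lemma}\label{lem:subspace}
If $y$ is small enough in terms of $n$, there is a subspace $W\subset\R^J$ of dimension at least $r/2$ such that $\|E_\xi\|^2\asymp(\Sigma/r)\,|\xi|^2$ for $\xi\in W$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:heegner}, $\langle P,P'\rangle=\delta_{PP'}\deg P+e_{PP'}$ for $P,P'\in J$, with $e_{PP'}=O(y^{n-1}/N)$. The squares of the eigenvalues of the symmetric matrix $(e_{PP'})$ add up to at most
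\[
Cr^2y^{2n-2}N^{-2}\leq Cy^{n-1}\,r\,(\Sigma/r)^2 .
\]
For small $y$, at least half of the eigenvalues are therefore at most $\frac12\min_J\deg P$ in absolute value. Let $W$ be the span of the corresponding eigenvectors.
\end{proof}

\begin{theorem}\label{thm:general}
For all $n$ and $M\geq0$ there are $c>0$ and $N_0$ with the following property. Let $\Lambda$ be an even lattice of signature $(2,n)$ that splits off $U^{\oplus2}\oplus E_8(-1)$, with $N\geq N_0$, and let $\mathcal G\subset\Eff(\F_\Lambda)$. If the closed cone spanned by $\mathcal G$ and $\NL(\F_\Lambda)$ contains $D+M\deg(D)\lambda$ for every effective divisor $D$, then $\#\mathcal G\geq e^{cN}$.
\end{theorem}

\begin{proof}
In this proof constants may also depend on $M$, but not on $y$. We choose $y$ small at the end. We may assume that $\mathcal G$ is finite and consists of classes of degree one. The hypothesis extends to all pseudoeffective $D$ by continuity. Let $W$ be as in Lemma \ref{lem:subspace}, and let $\gamma$ be its standard Gaussian measure.

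\emph{Step 1: many pseudoeffective classes.} By Proposition \ref{prop:random} there is $c_0>0$ such that the closed symmetric convex set
\[
K=\{\xi\in\R^{I_y}\mid\text{both classes }\lambda\pm c_0\Sigma^{-1/2}E_\xi\text{ are pseudoeffective}\}
\]
has Gaussian measure at least $1/2$. By Pr\'ekopa's theorem, the Gaussian measure of a slice of $K$ parallel to $W$ is an even log-concave function of the slice. It is largest at the central slice, so $\gamma(K\cap W)\geq1/2$.

Let $\xi\in K\cap W$ with $r/4\leq|\xi|^2\leq2r$, so that $\|E_\xi\|^2\asymp\Sigma$. The class $D=\lambda+c_0\Sigma^{-1/2}E_\xi$ has $\deg D\leq2$, because $2\lambda-D$ is pseudoeffective. So $D+M\deg(D)\lambda$ has degree at most $2(M+1)$, and its pairing with $E_\xi$ is $c_0\Sigma^{-1/2}\|E_\xi\|^2\asymp\Sigma^{1/2}$. Put $\beta=c_1\Sigma^{1/2}$ with $c_1>0$ small. Then some generator $x$, either in $\mathcal G$ or of the form $x_P$, satisfies
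\begin{equation}\label{eq:cap}
\langle x,E_\xi\rangle>\beta .
\end{equation}
This is impossible if $\|x\|\leq1/N$. By Lemma \ref{lem:large}, $x$ thus belongs to a fixed set $\mathcal G'$ of at most $\#\mathcal G+N^{b+1}$ classes.

\emph{Step 2: removing the distant prime divisors.} For a class $x$, let $\sigma_x$ be the norm of the linear form $\xi\mapsto\langle x,E_\xi\rangle$ on $W$. Lemma \ref{lem:subspace} gives
\begin{equation}\label{eq:bessel}
\sigma_x^2\leq C\,(\Sigma/r)\,\|x\|^2 .
\end{equation}
For a prime divisor $D$ we also have
\[
\sigma_{x_D}^2\leq\sum_{P\in J}\big(\deg P-Q(x_D,P)\big)^2\leq C+Cy^{n-1}\sqrt N\leq Cy^3\,\Sigma .
\]
Here we used Proposition \ref{prop:tube}, Lemma \ref{lem:heegner} for the degrees and for a possible term $P=D$, and the inequality $n-1-k\geq3$.

Let $\mathcal S$ be the finite set of classes $x_D$ with $\|x_D\|\geq y^{-2}$. For $x\in\mathcal S$ the two bounds on $\sigma_x$ give
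\[
\pi_x:=\gamma\{|\langle x,E_\xi\rangle|>\beta\}\leq2e^{-\beta^2/(2\sigma_x^2)}\leq2e^{-c/y^3}e^{-cr/\|x\|^2}.
\]
Group the $x\in\mathcal S$ according to $i=\lceil r/\|x\|^2\rceil$, which lies between $1$ and $2ry^4$. Lemma \ref{lem:code} with $a=i/r$ shows that the $i$-th group has at most $CN(i/y)e^{Cyi}$ elements. For small $y$ we obtain $\pi_x\leq1/2$ and
\[
\sum_{x\in\mathcal S}\pi_x\leq CNy^{-1}e^{-c/y^3}\sum_{i\geq1}i\,e^{Cyi-c(i-1)}\leq\tfrac14y^6N .
\]

Let $\Xi$ be the set of $\xi\in K\cap W$ such that $r/4\leq|\xi|^2\leq2r$ and $|\langle x,E_\xi\rangle|\leq\beta$ for all $x\in\mathcal S$. Closed symmetric convex sets satisfy $\gamma(K_1\cap K_2)\geq\gamma(K_1)\gamma(K_2)$ \cite{Roy14}; we need only the classical case, due to Khatri and \v{S}id\'ak, in which $K_2$ is a slab. The condition on $|\xi|$ fails with probability at most $2e^{-cr}$, since $r/2\leq\dim W\leq r$. Hence, for small $y$,
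\[
\gamma(\Xi)\geq\frac12\prod_{x\in\mathcal S}(1-\pi_x)-2e^{-cr}\geq\frac12e^{-y^6N/2}-2e^{-cyN}\geq e^{-y^6N}.
\]

\emph{Step 3: covering $\Xi$.} Each $x\in\mathcal G'$ is pseudoeffective of degree one, so it lies in the closed convex hull of the classes $x_D$. It is therefore a convex combination of elements of $\mathcal S$ and of one class $x^\flat$ with $\|x^\flat\|\leq y^{-2}$. If $\xi\in\Xi$ and $x$ satisfies \eqref{eq:cap}, then $\langle x^\flat,E_\xi\rangle>\beta$.

So $\Xi$ is covered by the half-spaces $\{\langle x^\flat,E_\xi\rangle>\beta\}$ with $x\in\mathcal G'$. By \eqref{eq:bessel} each has measure at most $e^{-cry^4}\leq e^{-c_2y^5N}$ for a constant $c_2>0$. We conclude that
\[
\#\mathcal G+N^{b+1}\geq\exp\big((c_2y^5-y^6)N\big).
\]
Fixing $y$ small enough for the steps above, and with $y<c_2/2$, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rays} and \ref{thm:approx}]
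Theorem \ref{thm:approx} is Theorem \ref{thm:general} for $\Lambda=U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle$. For Theorem \ref{thm:rays}, take $M=0$ and let $\mathcal G$ contain one non-zero class from each extremal ray that contains no NL divisor.
\end{proof}

\subsection{The slope in the Noether--Lefschetz cone}
Only polynomially many Heegner divisors are far from the ray of $\lambda$, and a union bound handles them all.

\begin{theorem}\label{thm:generalslope}
Let $\Lambda$ be an even lattice of signature $(2,n)$ that splits off $U^{\oplus2}\oplus E_8(-1)$, and let $\xi\in\R^{I_1}$ be a standard Gaussian vector. With high probability,
\[
cN^{1/4}\leq s(E_\xi)\leq CN^{1/4}\qquad\text{and}\qquad s^{NL}(E_\xi)\geq c\,(N/\log N)^{1/2}.
\]
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop:random} with $y=1$. For the second, fix $y=y(n)$ and $W\subset\R^J\subset\R^{I_1}$ as in Lemma \ref{lem:subspace}. By Lemma \ref{lem:heegner}(1) we can fix $\delta=\delta(n)>0$ with $\#I_\delta\leq r/4$. The subspace
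\[
W'=\{\eta\in W\mid\langle P,E_\eta\rangle=0\text{ for all }P\in I_\delta\}
\]
has dimension at least $r/4\asymp N$. Let $\eta$ be the orthogonal projection of $\xi$ to $W'$. We claim that with high probability
\begin{equation}\label{eq:test}
|\langle x_P,E_\eta\rangle|\leq C\sqrt{\log N}\qquad\text{for all }P.
\end{equation}

For $m(P)\leq\delta$ the pairing is zero. For $m(P)>\delta$ and $P'\in J$, Lemma \ref{lem:heegner} gives $|\langle x_P,P'\rangle|\leq\delta_{PP'}+CN^{-1/2}$. So $\langle x_P,E_\eta\rangle$ is Gaussian with variance $O(1)$, and a union bound covers all $P$ with $m(P)\leq N^b$. The remaining $P$ are covered by Lemma \ref{lem:large}, since $\|E_\eta\|\leq CN^{1/4}$ with high probability. This proves \eqref{eq:test}.

The vectors $\eta$ and $\xi-\eta$ are independent. So the quadratic form $\langle E_\xi,E_\eta\rangle$ in $\xi$ has expectation $\EE\|E_\eta\|^2\geq c\sqrt N$. Its variance is at most $2\sum_{P\in J}\sum_{P'\in I_1}\langle P,P'\rangle^2$, which is $O(1)$ by Lemma \ref{lem:heegner}. Also $\deg E_\xi$ is centered with variance $O(1)$.

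With high probability, whenever $s\lambda-E_\xi$ lies in $\NL(\F_\Lambda)$, we therefore get from \eqref{eq:test}
\[
c\sqrt N\leq|\langle s\lambda-E_\xi,E_\eta\rangle|\leq C\sqrt{\log N}\,(s-\deg E_\xi).
\]
Hence $s\geq c\,(N/\log N)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
Apply Theorem \ref{thm:generalslope} to the K3 lattice of degree $2d$, for which $N=2d$ and $I_1=\{P_0,\dots,P_d\}$.
\end{proof}

\end{document}
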